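\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\CAT}{\mathrm{CAT}(-1)}
\newcommand{\lor}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inter}{int}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\title[Simplicial volume rigidity in curvature at most $-1$]{Simplicial volume rigidity and stability for manifolds of curvature at most $-1$}
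\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov and Thurston showed that the volume of a closed hyperbolic $n$-manifold is $v_n$ times its simplicial volume, where $v_n$ is the volume of the regular ideal simplex. In this paper we prove that for $n\geq3$ this identity characterizes the hyperbolic metrics among all locally $\CAT$ metrics, Riemannian or not, on closed oriented manifolds. Every other such metric has strictly smaller volume. We also prove a stability theorem whose constants do not depend on the manifold: if the identity almost holds, then the metric is almost hyperbolic around most points. As a consequence, the volume rigidity theorem for maps of nonzero degree from hyperbolic manifolds holds for all locally $\CAT$ target manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed connected oriented $n$-manifold. Its simplicial volume is the homotopy invariant
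$$\|Y\|=\inf\Big\{\sum|a_\sigma|\ \Big|\ \sum a_\sigma\sigma \text{ is a real singular cycle representing }[Y]\Big\}.$$
Denote by $v_n$ the volume of the regular ideal simplex in $\Hn$. The basic computation of the theory is the following.

\begin{thm}\cite{Gromov,Thurston}\label{thm GT}
If $Y$ is hyperbolic, then $\Vol(Y)=v_n\|Y\|$.
\end{thm}

One half of this identity is known to persist, up to a constant, in variable curvature. If $Y$ is Riemannian with sectional curvature at most $-1$, then coning simplices along geodesics gives
\begin{equation}\label{eq old}
\Vol(Y)\leq \frac{\pi}{(n-1)!}\,\|Y\|,
\end{equation}
see \cite[Section 0.3]{Gromov} and \cite{IY}. Yamaguchi \cite{Yam} extended this estimate to singular spaces of curvature at most $-1$ and conjectured that the constant can be replaced by $v_n$ (see also \cite{FM}). The constant in (\ref{eq old}) is too large by a factor of order $\sqrt n$, so (\ref{eq old}) cannot single out any metric.

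In this paper we study the converse of Theorem \ref{thm GT}: among metrics of curvature at most $-1$, which ones satisfy $\Vol(Y)=v_n\|Y\|$, and which ones almost do? We allow $Y$ to be a topological manifold with a locally $\CAT$ length metric, and $\Vol$ then denotes the $n$-dimensional Hausdorff measure. Besides Riemannian metrics, this covers the branched covers of Gromov and Thurston \cite{GT} with their cone metrics and the strictly hyperbolized manifolds of Charney and Davis \cite{CD}.

\subsection{Rigidity} Our main result is a complete answer to the first question.

\begin{thm}\label{thm rigidity}
Let $Y$ be a closed connected oriented manifold of dimension $n\geq3$ with a locally $\CAT$ metric. Then
$$\Vol(Y)=v_n\|Y\|$$
if and only if $Y$ is isometric to a hyperbolic manifold. In all other cases $\Vol(Y)<v_n\|Y\|$.
\end{thm}

As far as we know, the published cases of this statement are the following.

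\noindent In dimension $2$: it is a consequence of the Gauss--Bonnet formula.

\noindent If $Y$ is homotopy equivalent to a hyperbolic manifold: it is due to Besson, Courtois and Gallot \cite{BCG} for Riemannian metrics. By geometrization, this covers all Riemannian metrics in dimension $3$. See \cite{CDNPSW} for singular metrics which also satisfy a lower Ricci bound.

In dimension at least $4$ these results presuppose a hyperbolic manifold, whereas in Theorem \ref{thm rigidity} it has to be produced. Hyperbolic space has also been characterized under an upper curvature bound by asymptotic invariants, such as the dimension of the boundary \cite{Bourdon,BK} or the Cheeger constant \cite{JWZ}. We do not use these characterizations.

The proof has three steps. We first compare a barycentric simplex with one well chosen hyperbolic simplex. This gives the weak inequality $\Vol(Y)\leq v_n\|Y\|$ and, more importantly for us, an error term. Second, in the case of equality the error term shows that efficient cycles converge to isometric copies of the regular ideal simplex, glued by reflections. Reflections of maximal simplices go back to Gromov's proof of Mostow rigidity \cite[Chapter 6]{Thurston}, and were used by Jungreis \cite{Jungreis} to describe the efficient cycles of hyperbolic manifolds. In variable curvature they do not suffice. Indeed, gluing regular ideal tetrahedra with seven around each edge gives a noncompact locally $\CAT$ manifold which is not hyperbolic. The third step excludes such cone singularities by confronting the compactness of $Y$ with the self-similarity of the cusps of the simplices.

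\begin{rem}
Theorem \ref{thm rigidity} fails for pseudomanifolds. Identifying two points of a closed hyperbolic manifold gives a locally $\CAT$ pseudomanifold with the same volume and the same simplicial volume.
\end{rem}

\subsection{Stability} Write $V(r)$ for the volume of a ball of radius $r$ in $\Hn$.

\begin{dfn}\label{dfn almost hyperbolic}
A point $x$ of a $\CAT$ $n$-manifold is \emph{$(r,\varepsilon)$-hyperbolic} if the closed ball of radius $r$ around $x$ has volume less than $V(r)+\varepsilon$, and is at pointed Gromov--Hausdorff distance less than $\varepsilon$ from a closed ball of radius $r$ in $\Hn$. A point of $Y$ is $(r,\varepsilon)$-hyperbolic if its lifts to the universal cover are.
\end{dfn}

These are open conditions on $x$. Let $T\subset\Hn$ be the regular ideal simplex and set
$$\theta(r)=\frac1{v_n}\Vol\{a\in T\mid d(a,\partial T)<2r\}.$$
This function depends only on $n$ and tends to $0$ as $r\to0$.

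\begin{thm}\label{thm stability}
For every $n\geq3$ and $r,\varepsilon>0$ there exists $\delta>0$ with the following property. If a closed connected oriented locally $\CAT$ $n$-manifold $Y$ satisfies
$$\Vol(Y)\geq(1-\delta)\,v_n\|Y\|,$$
then the set of points of $Y$ which are not $(r,\varepsilon)$-hyperbolic has volume at most $(\theta(r)+\varepsilon)\Vol(Y)$.
\end{thm}

No lower bound on the curvature or the injectivity radius, and no upper bound on the diameter, is required. In the presence of a lower curvature bound, the conclusion can be read on the curvature itself.

\begin{cor}\label{cor pinched}
For every $n\geq3$, $b>1$ and $\varepsilon>0$ there exists $\delta>0$ such that every closed connected oriented Riemannian $n$-manifold $Y$ with sectional curvature in $[-b^2,-1]$ and $\Vol(Y)\geq(1-\delta)v_n\|Y\|$ satisfies
$$\frac1{\Vol(Y)}\int_Y|\Scal+n(n-1)|\leq\varepsilon.$$
\end{cor}

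\subsection{Maps of nonzero degree} Theorem \ref{thm rigidity} extends the volume rigidity of \cite{BCG} for hyperbolic domains to singular targets.

\begin{cor}\label{cor degree}
Let $Y$ be as in Theorem \ref{thm rigidity} and let $g:M\to Y$ be a map of nonzero degree from a closed connected oriented $n$-manifold. Then
$$|\deg g|\,\Vol(Y)\leq v_n\|M\|,$$
and equality forces $Y$ to be hyperbolic. If $M$ is hyperbolic, then equality holds if and only if $g$ is homotopic to a locally isometric covering.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm rigidity} and $|\deg g|\,\|Y\|\leq\|M\|$. If $M$ is hyperbolic and equality holds, then $g$ is a map between closed hyperbolic manifolds of dimension at least $3$ with $\Vol(M)=|\deg g|\Vol(Y)$. Such a map is homotopic to a locally isometric covering \cite[Theorem 6.4]{Thurston}. The converse is Theorem \ref{thm GT}.
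\end{proof}

\subsection*{Plan of the paper.} In Section \ref{sec prelim} we recall what we need about volumes and degrees in $\CAT$ manifolds. In Section \ref{sec bary} we define barycentric simplices and compare them with hyperbolic ones. Simplices of almost maximal volume are described in Subsection \ref{sub almost maximal}. We deduce Theorem \ref{thm stability} in Subsection \ref{sub proof stability} and Corollary \ref{cor pinched} in Subsection \ref{sub proof pinched}. Section \ref{sec equality} deals with the case of equality. We extract a family of reflected simplices in Subsection \ref{sub family}, follow geodesics through it in Subsection \ref{sub galleries}, and prove Theorem \ref{thm rigidity} in Subsection \ref{sub proof rigidity}.

\section{Volumes and degrees}\label{sec prelim}

Throughout, $n\geq3$. By a \emph{$\CAT$ manifold} we mean a complete $\CAT$ space $X$ which is an oriented topological $n$-manifold. Such a space is proper and geodesically complete. Its geodesics are determined by their endpoints, its local geodesics are geodesics, and its balls are convex \cite{BH}. The universal cover of $Y$ is a $\CAT$ manifold, on which $\Gamma=\pi_1(Y)$ acts freely, properly and cocompactly.

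We call $x\in X$ \emph{regular} if its tangent cone is isometric to $\R^n$. We will use the following special case of the structure theory of Lytchak and Nagano.

\begin{thm}\cite[Theorems 1.1--1.3]{LN}\label{thm LN}
On a $\CAT$ manifold the measure $\Vol$ is locally finite and positive on nonempty open sets. Almost every point is regular, and an open subset of full measure is locally bi-Lipschitz homeomorphic to $\R^n$.
\end{thm}

Let $\Delta=\Delta^n\subset\R^{n+1}$ be the standard simplex, with the measure $dt=dt_1\cdots dt_n$, and let $F:\Delta\to X$ be Lipschitz. By Kirchheim \cite{Kirchheim}, at almost every point $F$ has a metric differential, which is a seminorm, and the area formula
\begin{equation}\label{eq area}
\mass(F|A):=\int_A JF(t)\,dt=\int_X\#\big(A\cap F^{-1}(x)\big)\,dx
\end{equation}
holds for Borel sets $A\subset\Delta$. Here $JF(t)$ is the volume of the Euclidean unit ball divided by the volume of the unit ball of the metric differential. In particular, if $d(F(t),F(s))\leq d(G(t),G(s))$ for some smooth map $G:\Delta\to\Hn$, one point $t$ of metric differentiability and all $s$, then $JF(t)\leq JG(t)$.

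Apply Rademacher's theorem and the Euclidean area formula in the charts of Theorem \ref{thm LN}. We find that for almost every $x$ the fibre $F^{-1}(x)$ consists of finitely many interior points, at each of which $F$ has local degree $\pm1$. The sum of these signs is the degree $\deg(F,x)$. We set
$$\vol(F)=\int_X\deg(F,x)\,dx,$$
so that $|\vol(F)|\leq\mass(F)$. For a simplex in $Y$ we define $\vol$ and $\mass$ by means of a lift.

Let $\sum a_\sigma\sigma$ be a fundamental cycle of $Y$ made of Lipschitz simplices. Its image in $H_n(Y,Y\setminus\{y\};\R)$ is the positive generator, so $\sum a_\sigma\deg(\sigma,y)=1$ for almost every $y$. Integrating, we get for every Borel set $B\subset Y$
\begin{equation}\label{eq cycle}
\Vol(Y)=\sum a_\sigma\vol(\sigma),\qquad \Vol(B)\leq\sum|a_\sigma|\mass\big(\sigma|\sigma^{-1}(B)\big).
\end{equation}

Finally we recall the theorem of Haagerup and Munkholm, together with its standard complement on maximizing sequences.

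\begin{thm}\cite{HM,FFM}\label{thm HM}
Every geodesic $n$-simplex in $\Hn$ has volume at most $v_n$. If $n\geq3$ and the volumes of a sequence of geodesic $n$-simplices tend to $v_n$, then after applying suitable isometries their vertices converge in $\Hn\cup\partial\Hn$ to the vertices of $T$.
\end{thm}

\section{Barycentric simplices}\label{sec bary}

\subsection{Definition} Simplices parametrized by centers of mass were used by Kleiner \cite{Kleiner} in spaces of curvature bounded above, and by Lafont and Schmidt \cite{LS} and Connell and Wang \cite{CW} to bound simplicial volumes from below. We use the center of mass for the hyperbolic cosine of the distance, which also appears in \cite{GLM}.

Let $p=(p_0,\dots,p_m)$ be a tuple of points in a $\CAT$ manifold $X$. For nonzero $t\in[0,\infty)^{m+1}$ set
$$\varphi_t(y)=\sum_{i=0}^m t_i\cosh d(y,p_i),\qquad f(t)=\min_{y\in X}\varphi_t(y).$$
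The function $f$ is homogeneous of degree one and nondecreasing in each variable.

\begin{lem}\label{lem barycenter}
The function $\varphi_t$ attains its minimum at a unique point $\sigma_p(t)$, and
\begin{equation}\label{eq convex}
\varphi_t(y)\geq f(t)\cosh d(y,\sigma_p(t))\qquad\text{for all }y\in X.
\end{equation}
The map $\sigma_p:\Delta^m\to X$ is Lipschitz.
\end{lem}

\begin{proof}
The minimum exists because $X$ is proper. Let $c:[0,d]\to X$ be the geodesic from a minimum point to another point $y$. In the hyperbolic plane, the hyperbolic cosine of the distance to a point satisfies $u''=u$ along geodesics. The $\CAT$ inequality thus gives
$$f(t)\leq\varphi_t(c(u))\leq\frac{\sinh(d-u)\,f(t)+\sinh(u)\,\varphi_t(y)}{\sinh d}.$$
Differentiating at $u=0$ we obtain (\ref{eq convex}), and hence uniqueness.

On $\Delta^m$ we have $1\leq f\leq\max_i\cosh d(p_0,p_i)$, so the image of $\sigma_p$ is bounded. Let $x=\sigma_p(s)$ and $y=\sigma_p(t)$. By (\ref{eq convex}), both $\varphi_s(y)-\varphi_s(x)$ and $\varphi_t(x)-\varphi_t(y)$ are at least $d(x,y)^2/2$. Adding them,
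$$d(x,y)^2\leq\sum_i(s_i-t_i)\big(\cosh d(y,p_i)-\cosh d(x,p_i)\big)\leq C\,|s-t|\,d(x,y),$$
where $C$ depends only on $p$.
\end{proof}

We call $\sigma_p$ the \emph{barycentric simplex} with vertices $p$. Its construction commutes with isometries, with passing to faces and with permuting the vertices. In particular, for $m=n$, a permutation of the vertices multiplies $\vol(\sigma_p)$ by its sign.

Replace each singular simplex of $Y$ by the projection of the barycentric simplex on the vertices of a lift. This defines a chain map which does not increase the $\ell^1$-norm, and geodesic homotopies show that it is chain homotopic to the identity. Therefore $\|Y\|$ can be computed with barycentric cycles.

\subsection{Comparison simplices} We view $\Hn$ as the upper sheet of the hyperboloid $\lor qq=1$ in $\R^{1,n}$, where $\lor\cdot\cdot$ has signature $(+,-,\dots,-)$. Thus $\cosh d(q,q')=\lor q{q'}$. We write $|q|=\lor qq^{1/2}$ and $o=(1,0,\dots,0)$.

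Let $x\in X$ be regular and identify its space of directions with the unit sphere of $\R^n$. If $e_y$ is the direction of the geodesic from $x$ to $y$, set
$$\ell_x(y)=\big(\cosh d(x,y),\ \sinh d(x,y)\,e_y\big)\in\Hn,\qquad \ell_x(x)=o.$$
The map $\ell_x$ preserves distances to $x$. It is $1$-Lipschitz, since angles in $X$ do not exceed comparison angles.

Fix $p=(p_0,\dots,p_n)$, write $\sigma=\sigma_p$ and $q_i=\ell_x(p_i)$, and define
$$f_x(t)=\Big|\sum t_iq_i\Big|,\qquad \sigma_x(t)=\frac{\sum t_iq_i}{f_x(t)},\qquad D(x)=|\det(q_0,\dots,q_n)|.$$
The map $\sigma_x$ parametrizes the geodesic simplex of $\Hn$ with vertices $q_i$. The volume form of $\Hn$ pulls back under $t\mapsto Q(t)/|Q(t)|$ to $\det(Q,\partial_1Q,\dots,\partial_nQ)|Q|^{-n-1}dt$. Hence on $\Delta$
\begin{equation}\label{eq model jacobian}
J\sigma_x(t)=\frac{D(x)}{f_x(t)^{n+1}}.
\end{equation}

\begin{lem}\label{lem comparison}
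Let $x$ be a regular point. For all $t$ we have
\begin{equation}\label{eq support}
f(t)\geq f_x(t)\cosh d\big(\ell_x(\sigma(t)),\sigma_x(t)\big)\geq f_x(t)
\end{equation}
and
\begin{equation}\label{eq contraction}
d(x,\sigma(t))\leq d(o,\sigma_x(t)).
\end{equation}
If moreover $x=\sigma(t)$, then $\sigma_x(t)=o$ and $f_x(t)=f(t)$.
\end{lem}

\begin{proof}
As $\ell_x$ is $1$-Lipschitz, for every $y\in X$
$$\varphi_t(y)\geq\sum t_i\lor{\ell_x(y)}{q_i}=f_x(t)\cosh d\big(\ell_x(y),\sigma_x(t)\big),$$
with equality at $y=x$. Taking $y=\sigma(t)$ gives (\ref{eq support}). Taking $y=x$ and using (\ref{eq convex}) gives
$$f(t)\cosh d(x,\sigma(t))\leq\varphi_t(x)=f_x(t)\cosh d(o,\sigma_x(t)).$$
Since $f\geq f_x$, this implies (\ref{eq contraction}).

Suppose now that $x=\sigma(t)$. By the first variation formula \cite[II.3.6]{BH}, the derivative of $\varphi_t$ along a geodesic leaving $x$ in the direction $e$ is
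$$-\Big\langle\sum t_i\sinh d(x,p_i)\,e_{p_i},\ e\Big\rangle.$$
It is nonnegative, and the directions of geodesics are dense in the unit sphere. So the sum vanishes, which means that $\sum t_iq_i=\varphi_t(x)\,o=f(t)\,o$.
\end{proof}

\subsection{The volume estimate} By Lemma \ref{lem comparison}, the Jacobian of $\sigma$ at $t$ is controlled by the comparison simplex at $x=\sigma(t)$, which varies with $t$. However, its denominator $f(t)$ dominates $f_x(t)$ for \emph{every} regular $x$. We can thus use one comparison simplex for all $t$, provided that we choose it so as to maximize the numerator.

\begin{prop}\label{prop volume}
Let $\sigma$ be a barycentric $n$-simplex with $\mass(\sigma)>0$, and let $D^*$ be the supremum of $D$ over the regular points of $\sigma(\Delta)$. Then $0<D^*<\infty$, and for every regular point $x$ with $D(x)>0$
\begin{equation}\label{eq key}
J\sigma(t)\leq\frac{D^*}{D(x)}\left(\frac{f_x(t)}{f(t)}\right)^{n+1}J\sigma_x(t)\qquad\text{for almost every }t\in\Delta.
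\end{equation}
In particular $\mass(\sigma)\leq v_n$.
\end{prop}

\begin{proof}
We have $D^*<\infty$ because $\sigma(\Delta)$ is bounded. By (\ref{eq area}) and Theorem \ref{thm LN}, for almost every $t$ either $J\sigma(t)=0$ or $y=\sigma(t)$ is regular. In the second case Lemma \ref{lem comparison} gives $d(\sigma(t),\sigma(s))\leq d(\sigma_y(t),\sigma_y(s))$ for all $s$, and $f_y(t)=f(t)$. Hence
$$J\sigma(t)\leq J\sigma_y(t)=\frac{D(y)}{f(t)^{n+1}}\leq\frac{D^*}{f(t)^{n+1}}.$$
This shows that $D^*>0$, and by (\ref{eq model jacobian}) it is the inequality (\ref{eq key}). Integrating it and using $f_x\leq f$ and Theorem \ref{thm HM}, we get $\mass(\sigma)\leq v_nD^*/D(x)$. Now let $D(x)$ tend to $D^*$.
\end{proof}

Together with (\ref{eq cycle}), the proposition yields the weak inequality
\begin{equation}\label{eq weak}
\Vol(Y)\leq v_n\|Y\|.
\end{equation}
The rest of the paper exploits the factor $(f_x/f)^{n+1}$ in (\ref{eq key}).

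\section{Almost equality}\label{sec almost}

\subsection{Simplices of almost maximal volume}\label{sub almost maximal}

Represent the vertices of $T$ by null vectors $\xi_0,\dots,\xi_n$ with $\lor{\xi_i}{\xi_j}=1$ for $i\neq j$, and set
$$f_\infty(t)=\Big|\sum t_i\xi_i\Big|=\Big(\sum_{i\neq j}t_it_j\Big)^{1/2},\qquad\tau(t)=\frac{\sum t_i\xi_i}{f_\infty(t)}.$$
The map $\tau$ identifies $\Delta$ minus its vertices with $T$, which we regard as a closed subset of $\Hn$, and we orient $T$ accordingly. For $\lambda\in(0,\infty)^{n+1}$ we write $\lambda t=(\lambda_0t_0,\dots,\lambda_nt_n)$. Jacobians of maps defined on $T$ are taken with respect to the hyperbolic volume.

\begin{prop}\label{prop almost maximal}
Let $\sigma_k$ be barycentric $n$-simplices with vertices $p^k$ in $\CAT$ manifolds $X_k$. Suppose that $\vol(\sigma_k)\to\epsilon v_n$, where $\epsilon=\pm1$. Then there exist $\lambda^k\in(0,\infty)^{n+1}$ such that the reparametrizations
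$$\begin{array}{rccl}
F_k:&T&\longrightarrow&X_k\\
&\tau(t)&\longmapsto&\sigma_k(\lambda^kt)
\end{array}$$
have the following properties.
\begin{enumerate}
\item[(i)] For $i\neq j$ we have $\lambda^k_i\lambda^k_j\cosh d(p^k_i,p^k_j)\to1$.
\item[(ii)] For every compact $K\subset T$ we have $d(F_k(a),F_k(a'))\to d(a,a')$ uniformly for $a,a'\in K$.
\item[(iii)] For every compact $K\subset T$ we have $JF_k\leq1+o(1)$ almost everywhere on $K$, uniformly, and $\limsup\mass(F_k|T\setminus K)\leq\Vol(T\setminus K)$.
\item[(iv)] Let $K',K$ be compact geodesic $n$-simplices with $K'\subset\inter K$, $K\subset\inter T$ and $\Vol(T\setminus K')<v_n/2$. For large $k$, the set $F_k(K')$ lies in a component of $X_k\setminus F_k(\partial K)$ on which the degree of $F_k|K$ is nonzero and has sign $\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop volume} to $\sigma_k$, at a regular point $x_k$ for which the ratio $\gamma_k=D^*/D(x_k)$ tends to $1$. Since $\mass(\sigma_k)\to v_n$, the volumes of the comparison simplices tend to $v_n$. By Theorem \ref{thm HM}, we can compose $\ell_{x_k}$ with an isometry of $\Hn$ to obtain a $1$-Lipschitz map $L_k$ such that
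$$\xi^k_i:=\lambda^k_i\,L_k(p^k_i)\longrightarrow\xi_i$$
for suitable $\lambda^k_i>0$. Let $f_k(t)$ be the value at $\lambda^kt$ of the function $f$ associated to $p^k$, and set
$$g_k(t)=\Big|\sum t_i\xi^k_i\Big|,\qquad\tau_k(t)=\frac{\sum t_i\xi_i^k}{g_k(t)}.$$
Then $g_k\to f_\infty$ uniformly on bounded sets. Also $\tau_k\to\tau$ and $J\tau_k/J\tau\to1$ locally uniformly away from the vertices of $\Delta$. In the new parameter, (\ref{eq support}) and (\ref{eq key}) read
\begin{equation}\label{eq new parameter}
\cosh d\big(L_kF_k\tau(t),\tau_k(t)\big)\leq\frac{f_k(t)}{g_k(t)},\qquad J(F_k\circ\tau)\leq\gamma_k\Big(\frac{g_k}{f_k}\Big)^{n+1}J\tau_k.
\end{equation}
Since $g_k\leq f_k$ and $\int_\Delta J\tau_k\to v_n$, the second inequality gives (iii).

\medskip
\noindent\emph{Uniform convergence of $f_k$ to $f_\infty$ on $\Delta$.} The integral of the left-hand side of the second inequality in (\ref{eq new parameter}) tends to $v_n$. Therefore
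$$\int_\Delta\Big(1-\big(g_k/f_k\big)^{n+1}\Big)J\tau_k\,dt\longrightarrow0.$$
The functions $J\tau_k=|\det(\xi^k_0,\dots,\xi^k_n)|\,g_k^{-n-1}$ are bounded below by a positive constant for large $k$. So $f_k/g_k\to1$ in measure on $\Delta$.

Fix $\eta>0$. For $t\in\Delta$, the cone over the box $t+[\eta,2\eta]^{n+1}$ meets $\Delta$ in a set whose measure is bounded below independently of $t$. For large $k$, each of these boxes thus contains a point $s$ with $f_k(s)\leq(1+\eta)g_k(s)$. By monotonicity of $f_k$,
$$g_k(t)\leq f_k(t)\leq f_k(s)\leq(1+\eta)g_k(s).$$
As $\eta$ is arbitrary and $f_\infty$ is uniformly continuous on bounded sets, the convergence follows.

\medskip
\noindent\emph{Proof of} (i). When only two coordinates of $t$ are nonzero, $\varphi_t$ attains its minimum on the geodesic joining the two corresponding vertices, and the minimum is the same as in $\Hn$. If $t^i$ denotes the $i$-th vertex of $\Delta$, we thus have $f_k(t^i)=\lambda_i^k$ and
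$$f_k(t^i+t^j)^2=(\lambda^k_i)^2+(\lambda^k_j)^2+2\lambda^k_i\lambda^k_j\cosh d(p^k_i,p^k_j).$$
These two quantities tend to $f_\infty(t^i)=0$ and $f_\infty(t^i+t^j)^2=2$, respectively.

\medskip
\noindent\emph{Proof of} (ii). By the first inequality in (\ref{eq new parameter}), $L_kF_k$ tends to the identity uniformly on $K$. As $L_k$ is $1$-Lipschitz, $d(F_k(a),F_k(a'))\geq d(a,a')-o(1)$ on $K$.

For the opposite inequality, fix $t\in\inter\Delta$ and let $y^k\in\R^{n+1}$ have coordinates $y^k_i=\lambda_i^k\cosh d(F_k\tau(t),p^k_i)$. By (\ref{eq convex}), for every $s$ in the domain of $\tau$
$$f_k(s)\cosh d\big(F_k\tau(s),F_k\tau(t)\big)\leq s\cdot y^k.$$
Moreover $f_k(s)\leq s\cdot y^k$ on the whole orthant, with equality at $s=t$. Varying one coordinate of $s$ around $t$ in both directions, we see that $y^k\to\nabla f_\infty(t)$. Now
$$s\cdot\nabla f_\infty(t)=f_\infty(s)\cosh d(\tau(s),\tau(t)).$$
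Hence $d(F_k(a),F_k\tau(t))\leq d(a,\tau(t))+o(1)$, uniformly for $a\in K$. Apply this to a finite set of points $\tau(t)$ whose $\eta$-neighbourhood contains $K$. The triangle inequality gives $d(F_k(a),F_k(a'))\leq d(a,a')+2\eta+o(1)$ on $K$, for every $\eta>0$.

\medskip
\noindent\emph{Proof of} (iv). By (ii), for large $k$ the connected set $F_k(K')$ misses $F_k(\partial K)$. Let $O_k$ be the component containing it and let $d_k$ be the degree of $F_k|K$ on $O_k$. In the integral defining $\vol(\sigma_k)$, the points of $K$ mapped to $O_k$ contribute $\int_{O_k}d_k\,dx$. All other points lie outside $K'$. So
$$\Big|\vol(\sigma_k)-\int_{O_k}d_k\,dx\Big|\leq\mass(F_k|T\setminus K'),$$
which is less than $v_n/2$ for large $k$ by (iii). Since $\vol(\sigma_k)\to\epsilon v_n$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm stability}}\label{sub proof stability}

We begin with a single simplex.

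\begin{lem}\label{lem one simplex}
For all $r,\varepsilon>0$ there exists $\delta_1>0$ with the following property. Let $\sigma$ be a barycentric $n$-simplex in a $\CAT$ manifold $X$ with $|\vol(\sigma)|\geq v_n-\delta_1$, and let $B\subset X$ be the set of points which are not $(r,\varepsilon)$-hyperbolic. Then
$$\mass\big(\sigma|\sigma^{-1}(B)\big)\leq(\theta(r)+\varepsilon/2)\,v_n.$$
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples to which Proposition \ref{prop almost maximal} applies. Let $A$ be the compact set of points of $T$ at distance at least $2r$ from $\partial T$. By (iii), $\limsup\mass(F_k|T\setminus A)\leq\theta(r)v_n$. It is thus enough to show that for large $k$ all points of $F_k(A)$ are $(r,\varepsilon)$-hyperbolic.

Choose $K'\subset K$ as in (iv), so large that $K'$ contains every point of $T$ at distance at least $r/2$ from $\partial T$. Let $\eta_k\to0$ bound the error in (ii) on $K$, and let $a\in A$. Since $d(a,\partial K)\geq3r/2$, for large $k$ the closed ball $\overline B(F_k(a),r)$ misses $F_k(\partial K)$. It is connected, so by (iv) it is contained in $F_k(K)$. Consequently
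$$F_k\big(\overline B(a,r-\eta_k)\big)\subset\overline B(F_k(a),r)\subset F_k\big(\overline B(a,r+\eta_k)\big).$$
By (ii), the pointed Gromov--Hausdorff distance between $\overline B(F_k(a),r)$ and $\overline B(a,r)$ tends to $0$. By (iii) and (\ref{eq area}), the volume of the first ball is at most $V(r)+o(1)$. Both estimates are uniform in $a\in A$.
\end{proof}

Now let $Y$ be as in Theorem \ref{thm stability}, with $0<\delta<1$, and set $\delta'=\frac{1+\delta}{1-\delta}-1$. By (\ref{eq weak}) we have $\|Y\|>0$. Choose a barycentric fundamental cycle with $\sum|a_\sigma|\leq(1+\delta)\|Y\|$, so that $v_n\sum|a_\sigma|\leq(1+\delta')\Vol(Y)$. By (\ref{eq cycle}),
$$\sum|a_\sigma|\big(v_n-|\vol(\sigma)|\big)\leq\delta'\Vol(Y),$$
and all terms are nonnegative by Proposition \ref{prop volume}. Hence the simplices with $|\vol(\sigma)|<v_n-\delta_1$ have total weight at most $\delta'\Vol(Y)/\delta_1$. We bound their mass by $v_n$ and apply Lemma \ref{lem one simplex} to the others. By (\ref{eq cycle}), the set of points which are not $(r,\varepsilon)$-hyperbolic has volume at most
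$$\Big((\theta(r)+\varepsilon/2)(1+\delta')+\frac{v_n\delta'}{\delta_1}\Big)\Vol(Y).$$
For $\delta$ small in terms of $n,r$ and $\varepsilon$, this is at most $(\theta(r)+\varepsilon)\Vol(Y)$, and the theorem is proved.

\subsection{Proof of Corollary \ref{cor pinched}}\label{sub proof pinched}

Let $E$ be the average over $Y$ of the nonnegative function $-\Scal-n(n-1)$. For $r\leq1$, let $\overline V(r)$ be the average over $y\in Y$ of the volume of the ball of radius $r$ around a lift of $y$. Below, $c_1,c_2,c_3$ are positive constants depending only on $n$ and $b$.

We first bound $\overline V(r)$ from below. Along a unit speed geodesic $c$, write the shape operator of the sphere of radius $s$ around $c(0)$ as $\coth(s)\,\mathrm{Id}+A(s)$. By comparison, $0\leq A(s)\leq b\,\mathrm{Id}$. Set $\alpha=\mathrm{tr}A$ and $q(s)=-\Ric(\dot c(s),\dot c(s))-(n-1)\geq0$. The trace of the Riccati equation gives $\alpha'+(2\coth s+b)\alpha\geq q$, that is,
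$$\big(e^{bs}\sinh^2(s)\,\alpha\big)'\geq e^{bs}\sinh^2(s)\,q.$$
Thus $\alpha(s)\geq c_1s^{-2}\int_0^su^2q(u)\,du$ for $s\leq1$. The volume density in polar coordinates is
$$\sinh^{n-1}(s)\exp\int_0^s\alpha\ \geq\ \sinh^{n-1}(s)\Big(1+\int_0^s\alpha\Big).$$
The geodesic flow preserves the Liouville measure, so for every $u$ the average of $q(u)$ over the unit tangent bundle of $Y$ is $E/n$. It follows that
$$\overline V(r)\geq V(r)+c_2r^{n+2}E.$$

On the other hand, by Bishop's inequality every ball of radius $r\leq1$ has volume at most $V(r)+c_3r^{n+2}$. If $\delta$ is given by Theorem \ref{thm stability} for $(r,\varepsilon')$, then
$$\overline V(r)\leq V(r)+\varepsilon'+(\theta(r)+\varepsilon')\,c_3r^{n+2}.$$
Hence $c_2E\leq\varepsilon'r^{-n-2}+c_3(\theta(r)+\varepsilon')$. Choosing first $r$ and then $\varepsilon'$ small enough, we get $E\leq\varepsilon$.

\section{The case of equality}\label{sec equality}

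In this section we assume that $\Vol(Y)=v_n\|Y\|$, and $X$ is the universal cover of $Y$. By invariance of domain, an isometric embedding into $X$ of a connected open subset of $\Hn$ has open image, and it either preserves or reverses the orientation.

\subsection{A family of reflected simplices}\label{sub family}

Let $T_j$ be the facet of $T$ opposite to $\xi_j$. Let $W$ be the free product of $n$ groups of order two, with generators $s_1,\dots,s_n$ and word length $|\cdot|$.

\begin{prop}\label{prop family}
There exist isometric embeddings $\iota_w:T\to X$, for $w\in W$, such that $\iota_w$ has orientation sign $(-1)^{|w|}$ and
$$\iota_w=\iota_{ws_j}\quad\text{on }T_j,\qquad\text{for }1\leq j\leq n.$$
\end{prop}

\begin{proof}
The simplicial volume can be computed with rational cycles. Hence there are integral barycentric cycles
$$z_k=\sum_{a=1}^{N_k}\epsilon_a\sigma_a,\qquad\epsilon_a=\pm1,$$
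representing $m_k[Y]$ with $N_k/m_k\to\|Y\|$. Here simplices may be repeated. By (\ref{eq cycle}) and our assumption, the average of the nonnegative numbers $v_n-\epsilon_a\vol(\sigma_a)$ tends to $0$.

Since $\partial z_k=0$, we can pair the facets of the summands so that paired facets coincide and cancel in $\partial z_k$. This makes the set of summands a graph of degree at most $n+1$. Given $\eta>0$, the proportion of summands with $\epsilon_a\vol(\sigma_a)<v_n-\eta$ tends to $0$. So does, for any fixed $l$, the proportion of summands within distance $l$ of those. We can therefore find $\eta_k\to0$, $l_k\to\infty$ and a summand of $z_k$ such that all summands within distance $l_k$ of it satisfy $\epsilon_a\vol(\sigma_a)\geq v_n-\eta_k$.

Lift this summand to $X$, and order its vertices into a tuple $p^{e,k}$ with $\vol(\sigma_{p^{e,k}})\geq v_n-\eta_k$, where $e$ is the identity of $W$. We define tuples $p^{w,k}$ for $|w|\leq l_k$ by induction on $|w|$. Suppose that $p^{w,k}$ lists the vertices of a lifted summand and that $|ws_j|>|w|$. Take the summand paired with it along the facet opposite to the $j$-th entry, and lift it so that the two facets coincide. Let $p^{ws_j,k}$ be obtained from $p^{w,k}$ by replacing the $j$-th entry by the remaining vertex of this lift. Because the two facets cancel, the two simplices ordered in this way occur in $z_k$ with opposite signs. Thus for every $w\in W$
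$$\vol(\sigma_{p^{w,k}})\longrightarrow(-1)^{|w|}v_n.$$

Proposition \ref{prop almost maximal} provides weights $\lambda^{w,k}$ and maps $F_k^w:T\to X$. Fix $w$ and $j$, and set $\mu^k_i=\lambda_i^{ws_j,k}/\lambda_i^{w,k}$ for $i\neq j$. The tuples $p^{w,k}$ and $p^{ws_j,k}$ agree outside the $j$-th entry. So (i) gives $\mu^k_i\mu^k_{i'}\to1$ for all distinct $i,i'$ different from $j$. There are $n\geq3$ such indices, and hence $\mu_i^k\to1$ for each of them. Moreover
\begin{equation}\label{eq facets}
F_k^{ws_j}(\tau(t))=F_k^w(\tau(\mu^kt))\qquad\text{whenever }\tau(t)\in T_j.
\end{equation}

After translating the whole family by an element of $\Gamma$, we may assume that $F_k^e$ sends a fixed point of $T$ to a bounded subset of $X$. By (ii), (\ref{eq facets}) and induction on $|w|$, the same is true for each $F_k^w$. As $X$ is proper, (ii) and a diagonal argument give a subsequence along which each $F_k^w$ converges locally uniformly to an isometric embedding $\iota_w$. By (\ref{eq facets}), $\iota_w=\iota_{ws_j}$ on $T_j$. Finally, let $K'\subset K$ be as in (iv) and $a\in K'$. For large $k$, the degree of $\iota_w|K$ at $\iota_w(a)$ equals that of $F^w_k|K$ at $F_k^w(a)$, so it has sign $(-1)^{|w|}$.
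\end{proof}

\subsection{Galleries}\label{sub galleries}

We now pass to the upper half space model $\R^{n-1}\times(0,\infty)$, with the vertex $\xi_0$ at infinity. We may assume that the other vertices of $T$ span a regular Euclidean simplex $S\subset\R^{n-1}$ inscribed in the unit sphere. The part of $T$ above height $1$ is then $S\times(1,\infty)$, and $T_1,\dots,T_n$ lie above the facets of $S$.

Let $\rho:W\to\mathrm{Isom}(\R^{n-1})<\mathrm{Isom}(\Hn)$ send $s_j$ to the reflection in $T_j$. Set $S_w=\rho(w)S$ and
$$\kappa_w=\iota_w\circ\rho(w)^{-1}:\ S_w\times(1,\infty)\longrightarrow X.$$
All the $\kappa_w$ are orientation preserving isometric embeddings. The prisms over $S_w$ and $S_{ws_j}$ are mirror images in a common vertical wall, on which $\kappa_w$ and $\kappa_{ws_j}$ agree. Note that the simplices $S_w$ may overlap, and that at this stage nothing forces the maps $\kappa_w$ to agree on the overlaps.

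\begin{lem}\label{lem gluing}
The map $\kappa$ obtained by gluing $\kappa_w$ and $\kappa_{ws_j}$ is an isometric embedding in a neighbourhood of each interior point of the common wall.
\end{lem}

\begin{proof}
Let $P,P'$ be the two prisms and $O$ the interior of their union. We first show that $\kappa$ is injective on $O$. If not, then $\kappa(a)=\kappa(a')$ for some $a\in\inter P$ and $a'\in\inter P'$. The points $a$ and $a'$ have the same distance to every point $m$ of the wall, so they are mirror images of each other. By uniqueness of geodesics in $X$, the segments $[a,m]$ and $[a',m]$ have the same image. The union of the segments $[a,m]$ has nonempty interior, and on it $\kappa_w$ coincides with the composition of the reflection with $\kappa_{ws_j}$. This contradicts the fact that both $\kappa_w$ and $\kappa_{ws_j}$ preserve the orientation.

By invariance of domain, $\kappa$ is a homeomorphism from $O$ to an open subset of $X$. Let $a\in P$ and $a'\in P'$ be close to an interior point of the wall. As small balls in $X$ are convex, the geodesic from $\kappa(a)$ to $\kappa(a')$ stays in $\kappa(O)$. Its preimage crosses the wall at a point $m$, so that
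$$d(\kappa(a),\kappa(a'))=d(a,m)+d(m,a')\geq d(a,a').$$
The opposite inequality follows by cutting the segment $[a,a']$ at the wall.
\end{proof}

Call $x\in\R^{n-1}$ \emph{generic} if it lies on none of the countably many hyperplanes spanned by facets of the $S_w$. Call a segment \emph{admissible} if its endpoints are generic and it misses all faces of codimension $2$ of all the $S_w$. If $x$ is generic, then $[x,x']$ is admissible for almost every $x'$.

Let $[x,x']$ be admissible and $x\in S_w$. We follow the segment from $x$. Each time it leaves the current simplex $S_{w_i}$ through the facet of type $j$, we set $w_{i+1}=w_is_j$.

\begin{lem}\label{lem gallery}
This process ends after finitely many steps, at an element $w'=w[x,x']$ with $x'\in\inter S_{w'}$. For all $h,h'>1$, the maps $\kappa_{w_i}$ send the hyperbolic geodesic from $(x,h)$ to $(x',h')$ to a geodesic of $X$. In particular
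\begin{equation}\label{eq gallery}
d\big(\kappa_w(x,h),\kappa_{w'}(x',h')\big)=d\big((x,h),(x',h')\big).
\end{equation}
\end{lem}

\begin{proof}
Suppose that there are infinitely many crossing points $x_i$. They converge to a point $x_\infty$ of the segment. Folding the segment into $S$ by the maps $\rho(w_i)^{-1}$ gives a path of finite length, which converges to some $a\in S$. From some stage on, all the facets hit by the folded path contain $a$. Two consecutive ones are distinct, so $a$ lies in a face of codimension $2$. From this stage on the reflections which occur fix $a$, so the point $\rho(w_i)a$ does not depend on $i$. Its distance to $x_i$ tends to $0$. Hence it equals $x_\infty$, contradicting admissibility.

The hyperbolic geodesic from $(x,h)$ to $(x',h')$ lies above $[x,x']$, at height at least $\min(h,h')$. It runs through the prisms over the $S_{w_i}$ and crosses their walls at interior points. By Lemma \ref{lem gluing} its image is a local geodesic, and hence a geodesic.
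\end{proof}

\subsection{Proof of Theorem \ref{thm rigidity}}\label{sub proof rigidity}

In view of Theorem \ref{thm GT} and the inequality (\ref{eq weak}), it remains to show that our assumption $\Vol(Y)=v_n\|Y\|$ forces $Y$ to be hyperbolic. We will find a hyperbolic ball of definite size arbitrarily high in the prisms, and then enlarge it by sliding it down.

\subsubsection*{A hyperbolic ball of definite size} Let $U_r\subset X$ be the set of points which are $(r,\varepsilon)$-hyperbolic for every $\varepsilon>0$. The ball of radius $r$ around such a point is isometric, center to center, to a ball of $\Hn$. By Theorem \ref{thm stability}, the image of $X\setminus U_r$ in $Y$ has volume at most $\theta(r)\Vol(Y)$. Since $Y$ is compact, the unit balls of $X$ project to $Y$ with uniformly bounded multiplicity. We can thus fix $r>0$ such that
\begin{equation}\label{eq small complement}
\Vol\big(B(y,1)\setminus U_r\big)<V(1)\qquad\text{for every }y\in X.
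\end{equation}

Let $H>3$ be arbitrary. Choose a generic point $x_0\in S$ and set $P_0=(x_0,H)$. The unit ball around $P_0$ lies above height $H/3$. For the points $(x,h)$ of this ball such that $[x_0,x]$ is admissible, set
$$\Phi(x,h)=\kappa_{e[x_0,x]}(x,h).$$
The map $\Phi$ is injective. Indeed, if two points have the same image, then by Lemma \ref{lem gallery} the geodesics joining them to $P_0$ are sent to the same geodesic of $X$. So they have the same length and, as $\kappa_e$ is injective, the same initial segment. The domain of $\Phi$ has full measure in the ball and is a countable union of Borel sets on which $\Phi$ is isometric. Hence the image of $\Phi$ has volume $V(1)$. It lies in $B(\kappa_e(P_0),1)$, so by (\ref{eq small complement}) it meets $U_r$.

We have thus found $u\in W$, a generic point $x_1\in S_u$ and a height $h_1\geq H/3$ such that $P_1=(x_1,h_1)$ is sent by $\kappa_u$ to a point $y_1\in U_r$. Let
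$$\psi:B(P_1,r)\longrightarrow B(y_1,r)$$
be the isometry which agrees with $\kappa_u$ near $P_1$.

\subsubsection*{Comparison of $\psi$ with the maps $\kappa_w$} Set $R=rh_1$ and let $Z\subset\R^{n-1}$ be the open Euclidean ball of radius $R$ around $x_1$. Then $Z\times\{h_1\}\subset B(P_1,r)$. We claim the following.

\medskip
\noindent$(*)$ \emph{Let $[x,x']\subset Z$ be admissible, with $x\in S_w$. If $\kappa_w=\psi$ near $(x,h_1)$, then $\kappa_{w[x,x']}=\psi$ near $(x',h_1)$.}
\medskip

Indeed, the hyperbolic geodesic from $(x,h_1)$ to $(x',h_1)$ stays in the convex set $B(P_1,r)$. By Lemma \ref{lem gluing}, the gallery defines an isometric embedding near each of its points. The set of points where this germ equals the germ of $\psi$ is open. It is also closed, since two isometric embeddings of a small ball into the hyperbolic ball $B(y_1,r)$ coincide as soon as they agree on a nonempty open set.

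\subsubsection*{Sliding down} Let $\Omega$ be the set of $x\in Z$ such that $[x_1,x]$ is admissible. It has full measure in $Z$. For $x\in\Omega$ write $w(x)=u[x_1,x]$, and define
$$\begin{array}{rccl}
\Psi:&\Omega\times(1,\infty)&\longrightarrow&X\\
&(x,h)&\longmapsto&\kappa_{w(x)}(x,h).
\end{array}$$
We show that $\Psi$ preserves distances.

Let $x,x'\in\Omega$ and suppose first that $[x,x']$ is admissible. Set $w''=w(x)[x,x']$. By $(*)$, both $\kappa_{w''}$ and $\kappa_{w(x')}$ agree with $\psi$ near $(x',h_1)$. So the two geodesics
$$h\longmapsto\kappa_{w''}(x',h),\qquad h\longmapsto\kappa_{w(x')}(x',h)$$
agree for $h$ close to $h_1$. Since $x'\in\inter S_{w''}$, every point of the first one has a neighbourhood in $X$ isometric to an open subset of $\Hn$, in which geodesics cannot branch. Hence they agree for all $h>1$. Now (\ref{eq gallery}) gives, for all $h,h'>1$,
$$d\big(\Psi(x,h),\Psi(x',h')\big)=d\big((x,h),(x',h')\big).$$
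For arbitrary $x,x'\in\Omega$, choose $x''\in\Omega$ such that both $[x,x'']$ and $[x',x'']$ are admissible. Almost every $x''$ will do. Letting $x''$ tend to $x'$ and using the triangle inequality, we obtain the same identity.

As $X$ is complete, $\Psi$ extends to an isometric embedding of the cylinder $Z\times(1,\infty)$.

\subsubsection*{Conclusion} We have $R\geq rH/3$, where $r$ is fixed and $H$ is arbitrary. Choose $H$ so large that $L=\frac12\log R$ exceeds the diameter of $Y$. The open hyperbolic ball of radius $L$ around $Q=(x_1,\sqrt R)$ lies between the heights $1$ and $R$, and its horizontal radius is $\sqrt R\sinh L<R$. It is thus contained in $Z\times(1,\infty)$.

Its image under $\Psi$ is open in $X$ by invariance of domain. It is closed in $B(\Psi(Q),L)$, because $\Psi$ is isometric and closed balls of $\Hn$ are compact. By connectedness it is equal to $B(\Psi(Q),L)$. This ball meets every $\Gamma$-orbit. Therefore every point of $Y$ has a neighbourhood isometric to an open subset of $\Hn$, and $Y$ is a hyperbolic manifold. This finishes the proof of the theorem.

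\end{document}
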